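\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\B}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
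\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\title[Michell trusses in finite elasticity]{Michell trusses in finite elasticity: the $\Gamma$-limit of optimal design at vanishing weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the minimal compliance problem for a hyperelastic body of volume $\e$, with a nonconvex stored energy of $p$-growth, in any dimension. We prove that its $\Gamma$-limit as $\e\to0$ is an optimal design problem for superpositions of nonlinear membranes. For isotropic materials in the plane, the optimal structures solve Michell's problem with the symmetry of the stress removed. We also show that under a load which cannot be carried by tension alone, every structure of volume $\e$ collapses once the strain level exceeds a fixed power of $\e$. This follows from a folding theorem for arbitrary sets of small measure.
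\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to find the vanishing weight limit of the minimal compliance problem in finite elasticity. In this problem, a volume $\e$ of elastic material has to be arranged in a design region so that it is as stiff as possible under a given load. For small $\e$, good designs consist of slender members. They are traditionally described by the truss theory of Michell \cite{Mi}, in which a bar resists tension and compression equally well.

\medskip

In linear elasticity the limit is now understood. Building on work of Kohn and Strang \cite{KS}, Allaire and Kohn \cite{AK} derived it formally. Olbermann \cite{O1,O2} treated it by $\Gamma$-convergence in dimensions two and three, with a Lagrange multiplier in place of the volume constraint. For the exact constraint, the limit was conjectured by Bouchitt\'e \cite{Bo}. Convergence of minima and minimizers to this limit was proved by Babadjian, Iurlano and Rindler \cite{BIR} for one isotropic Hooke's law, and by Andreakis, Iurlano and Rindler \cite{AIR} for all Hooke's laws and all dimensions. The companion conjecture on $L^1$ concentrations was settled by Gennaioli and Rindler \cite{GR}.

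These results on optimal design rely on convex duality: they are proved for stresses. Linear elasticity, however, does not see that slender members buckle. For a fixed microstructure, linearization commutes with homogenization \cite{MN}, while buckling changes the effective energy at finite strain \cite{Mu}. Which effect prevails when the volume tends to zero and the shape is optimized has, to our knowledge, not been determined for any frame indifferent material.

\medskip

We answer this question. Our main result, Theorem \ref{thm:main}, identifies the $\Gamma$-limit for nonconvex stored energies of $p$-growth in every dimension. In the limit, every light structure is at most as stiff as a superposition of the strings and membranes of \cite{ABP,LDR}, and the stiffness of every such superposition is attained. This is the nonlinear counterpart of Bouchitt\'e's conjecture. For planar isotropic materials the optimal designs are found by minimizing Michell's functional over stresses that need not be symmetric (Theorem \ref{thm:special}).

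The limit does not reduce to the linear one for small loads, because it has no stiffness in compression. No bracing, hierarchical or otherwise, can prevent this. Suppose that the load cannot be carried by tension alone. We show in Theorem \ref{thm:collapse} that every light structure then gives way through homeomorphisms with gradient close to the identity. We also show that collapse occurs as soon as the strain level exceeds $C\e^\beta$, where $\beta>0$ depends only on the dimension.

\medskip

Since duality is not available, we construct deformations of arbitrary sets of small measure directly. The first construction (Proposition \ref{prop:thin}) shows that most of such a set has a normal direction, at a scale that depends on the point. It is a version for sets of small positive measure of the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP} and of Alberti and Marchese \cite{AM}; for recent progress on related questions see \cite{Ga}. Its proof combines an argument of De Philippis and Rindler \cite{DPR} with subadditive cell problems, used in the spirit of \cite{AS}. The second construction (Theorem \ref{thm:fold}) folds space so that almost all of a given small set is moved almost rigidly. The folding of a single sheet is classical, see \cite{CM}. Here the set has no geometry to begin with, and we use instead the homogeneity of the unit ball of matrices.

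\medskip

The article is organized as follows. Section \ref{sec:setting} introduces the problem and states the planar isotropic case. Section \ref{sec:prelim} contains two tools. The general results are stated in Section \ref{sec:main}. We prove compactness and the upper bound in Section \ref{sec:upper}, the lower bound in Section \ref{sec:lower}, and the results on collapse in Section \ref{sec:collapse}. The appendix contains the proof of one of the tools.

\subsection*{Notation}
The letters $c,C$ denote positive constants that may change from line to line. For a matrix $F$, we write $|F|$ for the Frobenius norm, $\|F\|$ for the operator norm and $|F|_1$ for the sum of the singular values. The Lebesgue measure of a set $E$ is $|E|$, the complement of $E$ is $E^c$, and $B_r$ is the open ball of radius $r$ about the origin. We fix a standard mollifier $\varrho$ supported in $B_1$. Convergence of measures is weak* convergence.

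\section{Setting and a special case of the main result}\label{sec:setting}

Throughout, $n\ge2$, $1<p<\infty$, and $\Omega\subset\R^n$ is a bounded Lipschitz domain. The load is a function $g\in L^{p'}(\partial\Omega;\R^n)$ with $\int_{\partial\Omega}g\dd\mathcal H^{n-1}=0$, and $\pair gy:=\int_{\partial\Omega}g\cdot y\dd\mathcal H^{n-1}$. Unless stated otherwise, the stored energy $W:\R^{n\times n}\to[0,\infty)$ satisfies
\begin{equation}\label{eq:W}
W(F)\ge c|F|^p-C,\qquad |W(F)-W(F')|\le C(1+|F|+|F'|)^{p-1}|F-F'|.
\end{equation}
Examples are $\frac12\dist^2(F,SO(n))$ and the Saint Venant--Kirchhoff energy.

\subsection{The compliance minimization problem}
As in \cite{BIR,AIR}, let $\A_\e$ be the class of Lipschitz domains $\omega\subset\Omega$ with $\partial\Omega\subset\partial\omega$ and $|\omega|=\e$. We load $\omega$ by the traction $\e g$. Its compliance, divided by $\e$, is
\[
c_{g,\e}(\omega):=\sup\Big\{\pair g{y-\id}-\frac1\e\int_\omega W(\nabla y)\dd x:\ y:\R^n\to\R^n\text{ Lipschitz}\Big\}.
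\]
For $\omega\in\A_\e$, the supremum over $W^{1,p}(\omega;\R^n)$ is the same. The definition makes sense for every measurable $\omega$. We identify $\omega$ with the probability measure $\mu_\omega$ that has density $\e^{-1}\mathbf 1_\omega$. For a probability measure $\mu$ on $\Ob$ we set
\[
\G_{g,\e}(\mu):=\begin{cases}c_{g,\e}(\omega)&\text{if }\mu=\mu_\omega\text{ with }\omega\in\A_\e,\\+\infty&\text{otherwise.}\end{cases}
\]
If $g$ is replaced by $\delta g$, the typical strain in the material is of order $\delta$. Linear elasticity then predicts a compliance of order $\delta^2$.

\subsection{The Michell problem without symmetry}
A matrix valued measure $P$ on $\Ob$ \emph{balances} $g$ if $\int\nabla y:\mathrm dP=\pair gy$ for all $y\in C^1(\R^n;\R^n)$. Let $|P|_1$ be its variation measure with respect to the norm $|\cdot|_1$, and define
\begin{equation}\label{eq:m}
m(g):=\min\big\{|P|_1(\Ob):\ P\text{ balances }g\big\}.
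\end{equation}
This is a problem of optimal transport of vector measures, compare \cite{BB,Ci}. Michell's problem is \eqref{eq:m} restricted to symmetric $P$. We call its value $m_{\rm sym}(g)$.

We say that $g$ is \emph{carried by tension} if it is balanced by a measure with symmetric positive semidefinite values. Such loads are studied in \cite{BMMS}. We have $\tr F\le|F|_1$, with equality exactly for symmetric $F\ge0$. Testing with $y=\id$ therefore gives
\[
m(g)\ge\pair g\id,\quad\text{with equality if and only if $g$ is carried by tension.}
\]
In the case of equality, $m(g)=m_{\rm sym}(g)$.

\subsection{Convergence of optimal designs}
We call $\omega_\e\in\A_\e$ \emph{asymptotically optimal} if $c_{g,\e}(\omega_\e)-\inf_{\A_\e}c_{g,\e}\to0$.

\begin{theorem}\label{thm:special}
Let $n=2$ and $g\neq0$, and assume that $W(RFR')=W(F)$ for all $R,R'\in SO(2)$. For $s,t\ge0$ set
\[
w(s):=\min\{W(F):|Fe_1|=s\},\qquad w^*(t):=\sup_{s\ge0}\,(st-w(s)).
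\]
\begin{itemize}
\item[(i)] $\displaystyle\lim_{\e\to0}\inf_{\A_\e}c_{g,\e}=w^*(m(g))-\pair g\id$.
\item[(ii)] For every minimizer $P$ of \eqref{eq:m} there are asymptotically optimal shapes with $\mu_{\omega_\e}\to|P|_1/m(g)$.
\item[(iii)] If $w^*$ is strictly convex, every limit point of asymptotically optimal shapes has this form.
\end{itemize}
\end{theorem}

\begin{remark}
(i) As in Michell's theory, the optimal layout does not depend on the material.

(ii) For $W=\frac12\dist^2(\cdot,SO(2))$ we have $w^*(t)=t+t^2/2$, and hence
\[
\lim_{\e\to0}\inf_{\A_\e}c_{\delta g,\e}=\delta\big(m(g)-\pair g\id\big)+\tfrac12\delta^2m(g)^2 .
\]
The corresponding linearized problem has the limit $\frac12\delta^2m_{\rm sym}(g)^2$, see \cite{BIR}. The two values agree if $g$ is carried by tension. Otherwise the nonlinear one is of order $\delta$.

(iii) This is not merely the effect of a rigid rotation. Let $|\Omega|=1$, and let $g$ be the traction of the constant stress $\operatorname{diag}(2,-1)$. Among all rotations, the identity maximizes $\pair g\cdot$. Moreover $m(g)=m_{\rm sym}(g)=3$ and $\pair g\id=1$. So the limit is $2\delta+\frac92\delta^2$ instead of $\frac92\delta^2$.
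\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Quasiconvexity}
Let $f$ be a continuous function on matrices with $0\le f\le C(1+|\cdot|^p)$. Its quasiconvex envelope is
\[
Qf(F)=\inf\Big\{\fint_Uf(F+\nabla\psi)\dd x:\ \psi\in C_c^\infty(U;\R^n)\Big\},
\]
independently of the bounded open set $U$. It satisfies the second inequality in \eqref{eq:W}, with a constant that depends only on the growth bound. See \cite{Da} for these facts.

\begin{lemma}\label{lem:lsc}
Let $\nu\in\Sph$, and let $\nabla'$ denote the gradient along $\nu^\perp$. Let $f$ be a quasiconvex function on the linear maps $\nu^\perp\to\R^n$ with $0\le f\le C(1+|\cdot|^p)$. Let $U$ be bounded and open, $u_k\to u$ in $L^p(U;\R^n)$, $\sup_k\|\nabla'u_k\|_{L^p(U)}<\infty$ and $|N_k|\to0$. Then
\[
\liminf_{k\to\infty}\int_{U\setminus N_k}f(\nabla'u_k)\dd x\ge\int_Uf(\nabla'u)\dd x .
\]
\end{lemma}

\begin{proof}
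Pass to a subsequence that realizes the lower limit and such that, on almost every slice $U_t=U\cap\{x\cdot\nu=t\}$, we have $u_k\to u$ in $L^p$ and $\mathcal H^{n-1}(N_k\cap U_t)\to0$. For such $t$ and $\lambda>0$,
\[
\liminf_{k\to\infty}\Big(\int_{U_t\setminus N_k}f(\nabla'u_k)+\lambda\int_{U_t}|\nabla'u_k|^p\Big)\ge\int_{U_t}f(\nabla'u).
\]
Indeed, if the left side is finite, a subsequence realizing it converges weakly in $W^{1,p}(U_t)$ and generates a gradient Young measure. This measure is unchanged if the gradients are modified on $N_k$, and it satisfies Jensen's inequality for $f$ by \cite{KP}. Now apply Fatou's lemma in $t$ and let $\lambda\to0$.
\end{proof}

\subsection{Test fields for concentrated measures}
The next lemma is the source of all gains from small volume. It is proved in the appendix.

\begin{lemma}\label{lem:div}
Let $D\subset\R^n$ be an open ball or cube, $K\subset D$ compact and $\theta>0$. There are $c,C,\kappa_0>0$ with the following property. Let $O\subset\R^n$ be open with $|O\cap D|\le\kappa_0$. Let $\mu\ge0$ be an absolutely continuous measure of mass at most $1$ with $\mu(O^c)=0$ and $\mu(K)\ge\theta$. Then there is $\varphi\in C_c^\infty(D;\R^n)$ with
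\[
|\nabla\varphi|\le1,\qquad\dist(\cdot,O^c)\,|\nabla^2\varphi|\le C,\qquad\int\dv\varphi\dd\mu\ge c .
\]
\end{lemma}

\section{Membrane energies and the main results}\label{sec:main}

\subsection{Membrane energies}
For $\nu\in\Sph$ define
\[
W_\nu(F):=\min_{b\in\R^n}W(F+b\otimes\nu),\qquad M(F,\nu):=QW_\nu(F).
\]
Thus $M(\cdot,\nu)$ is the energy density of Le Dret and Raoult \cite{LDR} for a membrane with normal $\nu$.

\begin{lemma}\label{lem:M}
\begin{itemize}
\item[(i)] $M(F,\nu)$ depends only on $F|_{\nu^\perp}$, and is a quasiconvex function of this restriction. Moreover $M\le W$, and
$c|F|_{\nu^\perp}|^p-C\le M(F,\nu)\le C(1+|F|_{\nu^\perp}|^p)$.
\item[(ii)] If $s:=|A-I|\le\frac12$ and $\nu_A:=A^{-T}\nu/|A^{-T}\nu|$, then $M(FA,\nu)\le(1+Cs)M(F,\nu_A)+Cs$.
\item[(iii)] $|M(F,\nu)-M(F,\nu')|\le C|\nu-\nu'|(1+|F|^p)$. In particular $M$ is continuous.
\end{itemize}
\end{lemma}

\begin{proof}
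(i) The invariance and the bounds are inherited from $W_\nu$, the lower bound by Jensen's inequality. For quasiconvexity in $n-1$ variables, multiply a test field on $\nu^\perp$ by a cutoff in the variable $x\cdot\nu$ that equals $1$ on most of an interval.

(ii) By \eqref{eq:W}, $W(FA)\le(1+Cs)W(F)+Cs$. Since $A^T\nu_A$ is parallel to $\nu$, this gives $W_\nu(FA)\le(1+Cs)W_{\nu_A}(F)+Cs$. Now compose test fields with $A$.

(iii) Apply (ii) to a rotation with $A\nu=\nu'$ and $|A-I|\le C|\nu-\nu'|$, and use the local Lipschitz bound for $M(\cdot,\nu)$.
\end{proof}

A finite measure $V\ge0$ on $\Ob\times\Sph$ describes a superposition of membranes. Its compliance is
\[
\F_g(V):=\sup_{y\in C^1(\R^n;\R^n)}\Big\{\pair g{y-\id}-\int M(\nabla y(x),\nu)\dd V(x,\nu)\Big\}.
\]
This functional is convex and lower semicontinuous. For a probability measure $\mu$ on $\Ob$, let
\[
\G_g(\mu):=\min\{\F_g(V):\ V\text{ has first marginal }\mu\}.
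\]
By Lemma \ref{lem:M}(i) and the trace inequality, $\F_g$ is finite at the uniform distribution on $\Omega\times\Sph$. So $\min\G_g<\infty$.

\subsection{Statement of the main theorem}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:W}. Then $\G_{g,\e}$ $\Gamma$-converges to $\G_g$ as $\e\to0$. More precisely:
\begin{itemize}
\item[(i)] \emph{Compactness:} For any $\omega_\e\in\A_\e$, a subsequence of $\mu_{\omega_\e}$ converges to a probability measure on $\Ob$.
\item[(ii)] \emph{Lower bound:} If $\omega_\e\subset\Omega$ are measurable, $|\omega_\e|=\e$ and $\mu_{\omega_\e}\to\mu$, then
\[
\liminf_{\e\to0}c_{g,\e}(\omega_\e)\ge\G_g(\mu).
\]
\item[(iii)] \emph{Upper bound:} If $\G_g(\mu)<\infty$, there are $\omega_\e\in\A_\e$ with $\mu_{\omega_\e}\to\mu$ and $c_{g,\e}(\omega_\e)\to\G_g(\mu)$.
\end{itemize}
Consequently $\inf_{\A_\e}c_{g,\e}\to\min\G_g$, and the limit points of asymptotically optimal shapes are exactly the minimizers of $\G_g$.
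\end{theorem}

\begin{remark}
(i) If $M(\cdot,\nu)$ is convex for every $\nu$, which is always true for $n=2$, the minimax theorem gives
\[
\min\G_g=\sup_{y\in C^1}\Big\{\pair g{y-\id}-\max_{\Ob}\overline W(\nabla y)\Big\},\qquad\overline W(F):=\max_\nu M(F,\nu).
\]
For a quadratic form in the linearized strain, the same recipe for $\overline W$ gives the integrand of \cite{Bo}. In general we keep the orientations in the variable $V$.

(ii) For $W=\frac12\dist^2(\cdot,SO(n))$, the function $M$ is the tension field energy $\frac12\sum_i(\lambda_i-1)_+^2$, where the $\lambda_i$ are the singular values of $F|_{\nu^\perp}$; compare \cite{Pi,CM}. Hence $\overline W(F)$ is the same sum over the $n-1$ largest singular values of $F$.

(iii) As in \cite{LDR}, the growth condition \eqref{eq:W} does not exclude interpenetration. We do not identify the limit under that constraint, but Theorem \ref{thm:collapse}(i) shows that the loss of compressive stiffness persists under it.
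\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:special} from Theorem \ref{thm:main}]
Let $\tau$ be the vector $\nu$ rotated by $\pi/2$. By isotropy, $W_\nu(F)=w(|F\tau|)$. So $M(F,\nu)$ is the convex envelope of $w(|\cdot|)$ evaluated at $F\tau$, and the convex conjugate of this envelope is $w^*(|\cdot|)$. The associated integral functional is continuous on $L^p(V;\R^2)$. Convex duality \cite[Chapter III]{ET} therefore gives
\[
\F_g(V)+\pair g\id=\min\Big\{\int w^*(|q|)\dd V:\ q\in L^{p'}(V;\R^2),\ P_q\text{ balances }g\Big\},
\]
where $P_q$ is the first marginal of $(q\otimes\tau)V$ and $\min\emptyset=\infty$. The function $w^*$ is convex and nondecreasing. For a probability measure $V$ and admissible $q$ we get
\begin{equation}\label{eq:jensen}
\int w^*(|q|)\dd V\ge w^*\Big(\int|q|\dd V\Big)\ge w^*(|P_q|_1(\Ob))\ge w^*(m(g)).
\end{equation}
Conversely, let $P$ minimize \eqref{eq:m}, and take a measurable singular value decomposition $\mathrm dP/\mathrm d|P|_1=\sum_{i=1}^2s_ia_i\otimes\tau_i$. Let $\nu_i$ be the normal that corresponds to $\tau_i$. Set $V=m(g)^{-1}|P|_1\otimes\sum_is_i\delta_{\nu_i}$ and $q(x,\nu_i)=m(g)a_i(x)$. Then $P_q=P$, and equality holds in \eqref{eq:jensen}. This proves (i) and (ii).

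If $w^*$ is strictly convex, equality in \eqref{eq:jensen} forces $|q|=m(g)$ almost everywhere and $|P_q|_1(\Ob)=m(g)$. The first marginal $\mu$ of $V$ then satisfies $|P_q|_1\le m(g)\mu$, and both sides have the same mass. This proves (iii).
\end{proof}

\subsection{Collapse under compression}
Part (i) of the next theorem allows $W=+\infty$ for $\det F\le0$.

\begin{theorem}\label{thm:collapse}
Assume that $g$ is not carried by tension, and that $W\ge0$ vanishes on $SO(n)$. Let $\omega_\e\subset\Omega$ be any measurable sets with $|\omega_\e|=\e$.
\begin{itemize}
\item[(i)] Suppose only that $W$ is finite and continuous near the identity. There is $c>0$ such that for every small $r>0$ there are orientation preserving bi-Lipschitz homeomorphisms $y_\e$ of $\R^n$ with
\[
|\nabla y_\e-I|\le r,\qquad\lim_{\e\to0}\pair g{y_\e-\id}\ge cr^2,\qquad\lim_{\e\to0}\frac1\e\int_{\omega_\e}W(\nabla y_\e)\dd x=0 .
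\]
\item[(ii)] Suppose \eqref{eq:W}. There are $\beta=\beta(n)>0$ and constants $c,C>0$ that depend only on $\Omega,g,W$ such that
\[
c_{\delta g,\e}(\omega_\e)\ge c\delta-C\e^\beta\qquad\text{for all }0<\delta\le1 .
\]
\end{itemize}
\end{theorem}

So for such loads the linear prediction $O(\delta^2)$ fails for every design when $\e^\beta\ll\delta\ll1$. We do not know the best exponent. Part (ii) comes from a purely geometric statement.

\begin{theorem}\label{thm:fold}
There is $\beta=\beta(n)>0$ with the following property. Let $K\subset\R^n$ be compact, and let $y_0\in C^\infty(\R^n;\R^n)$ satisfy $\|\nabla y_0\|<1$ on $K$. There is $C$ such that for every measurable $\omega\subset K$ with $|\omega|=\e$ there is a smooth map $y$ with $\|\nabla y\|<1$ on $K$ and
\[
\sup|y-y_0|\le C\e^\beta,\qquad\int_\omega\dist(\nabla y,SO(n))\dd x\le C\e^{1+\beta}.
\]
\end{theorem}

\section{Proof of compactness and upper bound}\label{sec:upper}

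Compactness holds because $\Ob$ is compact. For the upper bound, fix $V$ with first marginal $\mu$ and $\F_g(V)=\G_g(\mu)<\infty$. Let $d_*$ be the bounded Lipschitz distance between measures.

We first note that
\begin{equation}\label{eq:cont}
\F_g(sV)\to\F_g(V)\quad\text{as }s\to1 .
\end{equation}
Indeed, by Lemma \ref{lem:M}(i) and scaling in $y$, finiteness of $\F_g(V)$ implies $\pair gy\le C\big\|\nabla y|_{\nu^\perp}\big\|_{L^p(V)}$. So the convex function $s\mapsto\F_g(sV)$ is finite on $(0,\infty)$.

\begin{lemma}\label{lem:approx}
Let $0<\eta<\frac13$ and $\gamma>0$. There are unit vectors $\nu_1,\dots,\nu_J$, finitely many disjoint open cubes $D\Subset\Omega$, and functions $\theta_j=\sum_D\theta_{D,j}\mathbf 1_D\ge0$ with the following properties. No two of $\nu_1,\dots,\nu_J,e_1,\dots,e_n$ are parallel. The measure $\sum_j\theta_j\dd x$ has mass $1-2\eta$ and $d_*$-distance at most $\gamma$ from $(1-2\eta)\mu$. For all $y\in W^{1,p}(\Omega;\R^n)$,
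\begin{equation}\label{eq:approx}
\pair g{y-\id}\le\F_g((1-3\eta)V)+\sum_j\int_\Omega\theta_jM(\nabla y,\nu_j)\dd x+\gamma\Big(1+\int_\Omega|\nabla y|^p\dd x\Big).
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $y\in C^1(\R^n;\R^n)$. Since $\Omega$ is Lipschitz, there is $v\in C_c^\infty(\R^n;\R^n)$ such that $T_z(x):=x+rv(x)+rz$ maps $\Ob$ into $\Omega$ for all small $r>0$ and $|z|\le1$; see \cite[Section 2]{EG}. Put $A(x)=I+r\nabla v(x)$. We test $\F_g((1-3\eta)V)$ with $y\circ T_z$ and use Lemma \ref{lem:M}(ii). For small $r$ this gives
\[
\pair g{y\circ T_z-\id}\le\F_g((1-3\eta)V)+(1-2\eta)\int M\big(\nabla y(T_zx),\nu_{A(x)}\big)\dd V+Cr .
\]
The function $f=y\circ T_z-y$ satisfies $\|f\|_{L^p(\Omega)}\le Cr\|\nabla y\|_{L^p(\Omega)}$ and $\|\nabla f\|_{L^p(\Omega)}\le C\|\nabla y\|_{L^p(\Omega)}$. The inequality $\|f\|_{L^p(\partial\Omega)}^p\le C\|f\|_{L^p(\Omega)}^{p-1}\|f\|_{W^{1,p}(\Omega)}$ then yields
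\[
|\pair g{y\circ T_z-y}|\le Cr^{1-1/p}\|\nabla y\|_{L^p(\Omega)} .
\]
Fix $r$ small in terms of $\eta$ and $\gamma$, and average over $z$ with weight $\varrho$. Divide $\Sph$ into small Borel pieces $Y_j$, and choose $\nu_j$ close to $Y_j$ in general position. Set
\[
\theta_j(x'):=(1-2\eta)\int\mathbf 1_{Y_j}(\nu_{A(x)})\,r^{-n}\varrho\Big(\frac{x'-x-rv(x)}r\Big)\dd V(x,\nu).
\]
These functions are smooth and compactly supported in $\Omega$, and $\sum_j\theta_j\le Cr^{-n}$. By Lemma \ref{lem:M}(iii), they have the required properties with $\gamma/2$ in place of $\gamma$ if the pieces are small enough. Finally replace each $\theta_j$ by its averages over the cubes of a sufficiently fine grid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Fix $\eta$ and $\gamma$, and take the data of Lemma \ref{lem:approx}.

\emph{Step 1: The shapes.} Let $a:=(\eta\e/(n|\Omega|))^{1/(n-1)}$. Let $\ell=\ell(\e)\ll\e^2$ be a period, to be chosen small. With $\{t\}$ denoting the fractional part, we define slabs, bars and a skin by
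\begin{align*}
S_j&:=\bigcup_D\big\{x\in D:\{x\cdot\nu_j/\ell\}<\e\theta_{D,j}\big\},\\
L&:=\bigcup_{i=1}^n\big\{x\in\Omega:\{x_k/\ell\}<a\text{ for all }k\ne i\big\},\\
\Sigma&:=\{x\in\Omega:\dist(x,\partial\Omega)<\e^2\}.
\end{align*}
If $\ell(\e)$ is small enough, then $\e^{-1}\mathbf 1_{S_j}\dd x\to\theta_j\dd x$ and $|L\cup\Sigma|\le(\eta+o(1))\e$. Two families of slabs overlap in measure $O(\e^2)$. The closure of the union of all these sets has measure less than $\e$. Remove from $\Omega$ finitely many disjoint closed balls that miss this closure and have total volume $|\Omega|-\e$. This gives $\omega_\e\in\A_\e$ containing the slabs, the bars and the skin, and
\[
\limsup_{\e\to0}d_*(\mu_{\omega_\e},\mu)\le\gamma+4\eta .
\]

\emph{Step 2: Interpolation.} Let $y$ be Lipschitz and $E:=\e^{-1}\int_{\omega_\e}|\nabla y|^p$. For $z\in\ell\Z^n$ let $m_z$ be the mean of $y$ over the node $z+(0,a\ell)^n$. Let $\hat y$ be the multilinear interpolation of these values on $\Omega':=\{x\in\Omega:\dist(x,\partial\Omega)>\e^2/3\}$. Translating a node along a bar shows that $|m_{z+\ell e_i}-m_z|^p$ is at most $C\ell^p$ times the mean of $|\nabla y|^p$ over the piece of bar swept out. Hence
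\[
\int_{\Omega'}|\nabla\hat y|^p\le Ca^{1-n}\int_L|\nabla y|^p\le\frac C{\eta\e}\int_L|\nabla y|^p .
\]
Let $x$ lie in a slab with normal $\nu_j$, and choose $i$ with $|\nu_j\cdot e_i|\ge n^{-1/2}$. Within distance $C_0\ell$ of $x$, where $C_0=C_0(n)$, the slab crosses a bar of direction $e_i$. Their intersection contains a ball of radius $c_\e\ell$, with $c_\e$ independent of $\ell$. The parts of the slab and of the bar in a ball of radius $2C_0\ell$ about $x$ are convex, provided that this ball lies in $D$. We apply Poincar\'e's inequality to these convex sets and sum over a covering with bounded overlap. This gives
\begin{equation}\label{eq:close}
\|y-\hat y\|_{L^p(R)}\le C_\e\ell\,\|\nabla y\|_{L^p(\omega_\e)}
\end{equation}
for the set $R$ of all points of $S_j\cap D$ at distance at least $4C_0\ell$ from $\partial D$. Poincar\'e's inequality on balls gives the same bound for the layer $R=\{x\in\Omega:\e^2/3<\dist(x,\partial\Omega)<2\e^2/3\}$, which lies well inside the skin. We require $C_\e\ell\le\e^3$.

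Let $\zeta$ be a cutoff with $|\nabla\zeta|\le C\e^{-2}$ that passes from $1$ to $0$ across this layer. Set $\bar y:=\zeta y+(1-\zeta)\hat y$. Then $\bar y=y$ on $\partial\Omega$, and for small $\e$
\begin{equation}\label{eq:ext}
\int_\Omega|\nabla\bar y|^p\le\frac C{\eta\e}\int_{L\cup\Sigma}|\nabla y|^p+\e E,
\end{equation}
where $C$ depends only on $\Omega$ and $p$.

\emph{Step 3: Passage to the limit.} By \eqref{eq:ext}, $\pair gy\le C_\eta E^{1/p}$. Together with \eqref{eq:W}, this shows that $c_{g,\e}(\omega_\e)$ is bounded, and that $E$ is bounded for deformations $y_\e$ that attain it up to an error $\e$. We add constants and pass to a subsequence that realizes $\limsup c_{g,\e}(\omega_\e)$. We may then assume that $\bar y_\e\wto y$ in $W^{1,p}(\Omega;\R^n)$, so that $\pair g{y_\e}\to\pair gy$. By \eqref{eq:W} and \eqref{eq:ext},
\begin{equation}\label{eq:bars}
\liminf_{\e\to0}\frac1\e\int_{L\cup\Sigma}W(\nabla y_\e)\ge c_0\eta\int_\Omega|\nabla y|^p-C\eta,
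\end{equation}
where $c_0,C$ depend only on $\Omega$ and $W$.

Let $S_j^*:=S_j\setminus(L\cup\bigcup_{i\neq j}S_i)$. We claim that
\begin{equation}\label{eq:slabs}
\liminf_{\e\to0}\frac1\e\int_{S_j^*\cap D}W(\nabla y_\e)\ge\theta_{D,j}\int_DM(\nabla y,\nu_j).
\end{equation}
Write $\nu=\nu_j$ and $\theta=\theta_{D,j}$, assume $\theta>0$, and let $D'\Subset D$ be open. The map
\[
\pi(x):=x-(1-\e\theta)\,\ell\,\{x\cdot\nu/\ell\}\,\nu
\]
compresses each period onto its slab. It is injective with Jacobian $\e\theta$, and it is a translation on each hyperplane parallel to $\nu^\perp$. Put $u_\e:=y_\e\circ\pi$. Then $\nabla'u_\e=(\nabla'y_\e)\circ\pi$ is bounded in $L^p(D')$. By \eqref{eq:close}, $u_\e-\bar y_\e\circ\pi\to0$ in $L^p(D')$. Also
\[
|\bar y_\e(\pi x)-\bar y_\e(x)|\le\int_0^\ell|\nabla\bar y_\e(x-t\nu)|\dd t .
\]
Hence $u_\e\to y$ in $L^p(D')$.

The bars lie in slabs of relative thickness $a$ that are normal to the coordinate axes. Neither these nor the $S_i$ with $i\ne j$ are parallel to $\nu^\perp$. So $N_\e:=D'\setminus\pi^{-1}(S_j^*)$ has measure $O(a+\e)$. Since
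\[
\frac1\e\int_{S_j^*\cap D}W(\nabla y_\e)\ge\theta\int_{D'\setminus N_\e}M(\nabla'u_\e,\nu),
\]
Lemma \ref{lem:lsc} gives \eqref{eq:slabs} as $D'\uparrow D$.

\emph{Step 4: Conclusion.} For small $\e$ the sets $L\cup\Sigma$ and $S_j^*$ are disjoint. Choose $\gamma=\min\{c_0,1\}\eta$. Then \eqref{eq:approx}, \eqref{eq:bars} and \eqref{eq:slabs} give
\[
\limsup_{\e\to0}c_{g,\e}(\omega_\e)\le\F_g((1-3\eta)V)+C\eta .
\]
Let $\eta\to0$ slowly as $\e\to0$ and use \eqref{eq:cont}. We obtain shapes with $\mu_{\omega_\e}\to\mu$ and $\limsup c_{g,\e}(\omega_\e)\le\G_g(\mu)$. The reverse inequality is part (ii).
\end{proof}

\section{Proof of the lower bound}\label{sec:lower}

We first show that every set of small measure looks like a union of thin sheets, in a sense that is adapted to building deformations. For a cube $Q$ of side $\ell_Q$, let $Q^\circ$ be the concentric closed cube of side $(1-2\eta)\ell_Q$.

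\begin{proposition}\label{prop:thin}
For every $\eta\in(0,\frac14)$ there is $\e_0=\e_0(n,\eta)>0$ with the following property. If $\omega\subset\R^n$ is measurable and $0<|\omega|\le\e_0$, there are finitely many disjoint open cubes $Q$ with $\ell_Q\le\eta$, unit vectors $\nu_Q$ and functions $h_Q\in C^1_c(Q)$ such that $|\nabla h_Q|\le3$, $|h_Q|\le\eta^2\ell_Q$ and
\[
\Big|\omega\setminus\bigcup_QQ^\circ\Big|+\sum_Q\int_{\omega\cap Q}|\nabla h_Q-\nu_Q|\dd x\le C(n)\,\eta\,|\omega| .
\]
\end{proposition}

\begin{proof}
Let $\mu$ be the normalized Lebesgue measure on $\omega$. A small $\kappa>0$ and an integer $N\ge\eta^{-2}$ will be chosen depending on $n$ and $\eta$.

\emph{Step 1: Nested partitions.} Take an open set $O_0\supset\omega$ with $|O_0|\le2|\omega|$. Let $O_{j+1}$ be the union of all open axis-parallel cubes $R$ with $|R\cap O_j|>\kappa|R|$. Then $O_j\subset O_{j+1}$, and $|O_{j+1}|\le3^n\kappa^{-1}|O_j|$ by Vitali's lemma. We choose $\e_0$ so small that $|O_N|\le\eta^n$. Put $d_j:=\dist(\cdot,O_j^c)$.

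For $z\in[0,1)^n$ consider the dyadic grid translated by $z$. Let $\W_j$ be the family of its maximal cubes $Q$ with $3Q\subset O_j$. These cubes partition $O_j$ up to a null set, have side at most $\eta$, and satisfy $\ell_Q\le d_j\le C\ell_Q$ on $Q$. Each cube of $\W_{j-1}$ lies in a cube of $\W_j$.

For $Q\in\W_j$, the cube $7Q$ meets $O_j^c$, so $|7Q\cap O_{j-1}|\le\kappa|7Q|$. It follows that
\begin{equation}\label{eq:sep}
|Q\cap O_{j-1}|\le C\kappa|Q|,\qquad d_{j-1}\le C\kappa^{1/n}\ell_Q\quad\text{on }Q .
\end{equation}
In particular, for $j\geq 2$,
\begin{equation}\label{eq:sep2}
\ell_{Q'}\le C\kappa^{1/n}d_{j-1}\quad\text{on each }Q'\in\W_{j-2}.
\end{equation}
Let $b_j:=1-\sum_{Q\in\W_j}\mu(Q^\circ)$. For given $x$ and $j$, the side of the cube of $\W_j$ that contains $x$ is one of at most $C$ dyadic numbers, determined by $d_j(x)$ alone. For each of these sides, the set of $z$ for which $x$ lies in a collar $Q\setminus Q^\circ$ has measure at most $2n\eta$. So $\int b_j\dd z\le C\eta$. We fix $z$ with $\sum_{j=2}^Nb_j\le CN\eta$.

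\emph{Step 2: A level at which the cell problems are stationary.} For a cube $Q$ with $\mu(Q)>0$ and $\xi\in B_1$, define
\[
a_Q(\xi):=\inf\Big\{\fint_Q|\xi+\nabla h|\dd\mu:\ h\in C_c^1(Q),\ |\xi+\nabla h|\le1\text{ in }Q\Big\}.
\]
This function is convex, and $0\le a_Q(\xi)\le|\xi|$. Let $a_j(x,\cdot):=a_Q$ for $x\in Q\in\W_j$. Gluing test functions gives $a_Q\le\fint_Qa_{j-2}\dd\mu$ for $Q\in\W_j$. Hence $\int a_j^2\dd\mu\le\int a_ja_{j-2}\dd\mu$, and
\[
e_j:=\int\!\!\int_{B_1}|a_{j-2}-a_j|^2\dd\xi\dd\mu\le\int\!\!\int_{B_1}(a_{j-2}^2-a_j^2)\dd\xi\dd\mu .
\]
Thus $\sum_{j=2}^Ne_j\le2|B_1|$. We fix $j\in\{2,\dots,N\}$ with $b_j\le C\eta$ and $e_j\le C/N$. Call $Q\in\W_j$ \emph{regular} if
\[
\mu(Q^\circ)\ge\tfrac12\mu(Q)>0\qquad\text{and}\qquad\fint_Q\int_{B_1}|a_{j-2}-a_Q|^2\dd\xi\dd\mu\le N^{-1/2}.
\]
The other cubes have total mass at most $2b_j+CN^{-1/2}\le C\eta$.

\emph{Step 3: Stationary cell problems are degenerate.} We claim that if $\kappa$ is small and $N$ is large, depending only on $n$ and $\eta$, then every regular cube $Q$ has a unit vector $\nu_Q$ with
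\begin{equation}\label{eq:deg}
\fint_Qa_{j-2}(x,\nu_Q/2)\dd\mu(x)<\eta .
\end{equation}
Suppose not. Then there is a sequence of counterexamples with $\kappa_k\to0$ and $N_k\to\infty$. Rescale so that $Q=(0,1)^n$, and let $\mu_k$ be the normalized restriction of the measure to $Q$. We suppress the index $k$ elsewhere.

Along a subsequence, $a_Q$ converges locally uniformly in $B_1$ to a convex function $a$. Convex functions from $B_1$ to $[0,1]$ are uniformly Lipschitz on $B_{7/8}$. So regularity implies
\begin{equation}\label{eq:unif}
\int\sup_{|\xi|\le3/4}|a_{j-2}(x,\xi)-a(\xi)|\dd\mu_k(x)\to0 .
\end{equation}
Therefore $a(\nu/2)\ge\eta$ for every unit vector $\nu$, while $a(0)=0$. Thus there is no direction in which $a$ is constant throughout $B_{2/3}$. Hence there are points of differentiability $\xi_1,\dots,\xi_n\in B_{2/3}$ whose gradients $p_i=\nabla a(\xi_i)$ are linearly independent.

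By \eqref{eq:sep}, Lemma \ref{lem:div} applies for large $k$ with $D=Q$, $K=Q^\circ$, $\theta=\frac12$ and $O=O_{j-1}$. Write the resulting field as $\varphi=-\sum_i\psi_ip_i$. The scalar functions $\psi_i\in C_c^\infty(Q)$ have gradients bounded independently of $k$, and
\begin{equation}\label{eq:gain}
\sum_i\int p_i\cdot\nabla\psi_i\dd\mu_k\le-c<0 .
\end{equation}
By \eqref{eq:sep2}, the oscillation of $\nabla\psi_i$ on each $Q'\in\W_{j-2}$ is at most $\gamma_k:=C\kappa_k^{1/n}$.

Fix $i$, and fix $t\in(0,1)$ so small that $|\xi_i+t\nabla\psi_i|\le\frac34$. For $Q'\in\W_{j-2}$ with $Q'\subset Q$, let $\xi'$ be the value of $\xi_i+t\nabla\psi_i$ at the center of $Q'$. Let $h_{Q'}$ be almost optimal for $a_{Q'}(\xi')$. Set
\[
h:=t\psi_i+(1-4\gamma_k)\sum_{Q'}h_{Q'},
\]
where the sum runs over finitely many cubes that carry almost all of $\mu_k$. On such a cube,
\[
|\xi_i+\nabla h|\le\gamma_k+(1-4\gamma_k)|\xi'+\nabla h_{Q'}|+4\gamma_k|\xi'|\le1 .
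\]
So $h$ is admissible for $a_Q(\xi_i)$, and by \eqref{eq:unif}
\[
a(\xi_i)\le\int a(\xi_i+t\nabla\psi_i)\dd\mu_k+o(1)\qquad\text{as }k\to\infty .
\]
We sum over $i$ and use \eqref{eq:gain} and the differentiability of $a$ at $\xi_i$. Letting $k\to\infty$ gives $0\le-ct+o(t)$. This is false for small $t$, which proves the claim.

\emph{Step 4: Conclusion.} For regular $Q$, take $h_{Q'}$ almost optimal for $a_{Q'}(\nu_Q/2)$. Set $h_Q:=-2\sum h_{Q'}$, summed over sufficiently many $Q'\in\W_{j-2}$ in $Q$. Then $|\nabla h_Q|\le3$, and $\fint_Q|\nabla h_Q-\nu_Q|\dd\mu\le2\eta$ by \eqref{eq:deg}. By \eqref{eq:sep},
\[
|h_Q|\le C\max\ell_{Q'}\le C\kappa^{1/n}\ell_Q\le\eta^2\ell_Q
\]
if $\kappa$ is small. Finally we keep a sufficiently large finite family of regular cubes.
\end{proof}

Now let $\omega_\e\subset\Omega$ be measurable with $|\omega_\e|=\e$. Apply Proposition \ref{prop:thin} with $\eta=\eta_\e\to0$, and define
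\[
V_\e:=\frac1\e\sum_Q\big(\mathbf 1_{\omega_\e\cap Q^\circ}\dd x\big)\otimes\delta_{\nu_Q}.
\]
These measures depend neither on $W$ nor on $g$. The first marginal of $V_\e$ differs from $\mu_{\omega_\e}$ by $o(1)$ in total variation. In the next lemma, $W$ only needs to be continuous.

\begin{lemma}\label{lem:wrinkle}
Let $y\in C^1(\R^n;\R^n)$, $f\in C(\Ob\times\Sph)$, $\gamma>0$ and $\Lambda\in(0,\infty]$. Assume that for each $(x,\nu)\in\Ob\times\Sph$ there are $\psi,b\in C_c^\infty((0,1)^n;\R^n)$ with $|\nabla\psi|+|b|\le\Lambda$ and
\begin{equation}\label{eq:cell}
\int_{(0,1)^n}W\big(\nabla y(x)+\nabla\psi(\zeta)+b(\zeta)\otimes\nu\big)\dd\zeta<f(x,\nu)+\gamma .
\end{equation}
Then there are $y_\e\in C^1(\R^n;\R^n)$ with $y_\e\to y$ uniformly, $|\nabla y_\e-\nabla y|\le3\Lambda+o(1)$ and
\[
\frac1\e\int_{\omega_\e}W(\nabla y_\e)\dd x\le\int f\dd V_\e+\gamma+o(1).
\]
\end{lemma}

\begin{proof}
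Condition \eqref{eq:cell} is open in $(x,\nu)$. By compactness, there is a finite list of pairs $(\psi,b)$ such that, for small $\e$ and each cube $Q$, one pair from the list satisfies \eqref{eq:cell} at $(x,\nu_Q)$ for all $x\in Q\cap\Ob$.

Consider a grid of mesh $s=\eta\ell_Q$, translated by a vector to be chosen. Its tiles $x_T+(0,s)^n$ that lie in $Q$ cover $Q^\circ$ up to a null set. On each of them we put
\[
y_\e(x):=y(x)+s\,\psi\Big(\frac{x-x_T}s\Big)+h_Q(x)\,b\Big(\frac{x-x_T}s\Big).
\]
We do this for every $Q$, and put $y_\e=y$ elsewhere. Since $|h_Q|\le\eta s$, on the tiles we have
\[
\nabla y_\e=\nabla y+\nabla\psi+b\otimes\nabla h_Q+O(\eta).
\]
This gives the first two assertions, and shows that $\nabla y_\e$ is bounded on $\Ob$ uniformly in $\e$. By Proposition \ref{prop:thin} and the continuity of $W$,
\[
\int_{\omega_\e}W(\nabla y_\e)\le\sum_Q\int_{\omega_\e\cap Q^\circ}W(\nabla y+\nabla\psi+b\otimes\nu_Q)+o(\e),
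\]
uniformly in the translations. For fixed $x\in Q^\circ$ and a uniformly random translation, the position $(x-x_T)/s$ of $x$ in its tile is uniformly distributed in $(0,1)^n$. By \eqref{eq:cell}, the mean of the term belonging to $Q$ is at most $\int_{\omega_\e\cap Q^\circ}(f(x,\nu_Q)+\gamma)\dd x$. We choose for each $Q$ a translation that does not exceed the mean.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Pass to a subsequence that realizes the lower limit and along which $V_\e\to V$. The first marginal of $V$ is $\mu$. Let $y\in C^1(\R^n;\R^n)$ and $\gamma>0$. By the growth of $W$ and a cutoff outside $\Ob$, $C^1$ maps are admissible in $c_{g,\e}$.

The hypothesis of Lemma \ref{lem:wrinkle} holds with $f(x,\nu)=M(\nabla y(x),\nu)$ and $\Lambda=\infty$. To see this, choose $\psi$ almost optimal in the formula for $QW_\nu$. On each cube of a fine partition, take $b$ constant and equal to a minimizer in the definition of $W_\nu$ at the center, and then cut it off near the faces. Testing $c_{g,\e}(\omega_\e)$ with $y_\e$ gives
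\[
\liminf_{\e\to0}c_{g,\e}(\omega_\e)\ge\pair g{y-\id}-\int M(\nabla y,\nu)\dd V-\gamma .
\]
Since $y$ and $\gamma$ are arbitrary, the lower limit is at least $\F_g(V)\ge\G_g(\mu)$.
\end{proof}

\section{Proof of the results on collapse}\label{sec:collapse}

\subsection{Proof of Theorem \ref{thm:collapse}}
Write $e(u)=\frac12(\nabla u+\nabla u^T)$. There is $u\in C_c^\infty(\R^n;\R^n)$ with $e(u)\le-I$ on $\Ob$ and $\pair gu>0$. Otherwise, by scaling and adding small multiples of $\id$, we would have $\pair gu\ge0$ whenever $e(u)\ge0$ on $\Ob$. Then $e(u)\mapsto\pair gu$ would be a well defined positive functional on a subspace of $C(\Ob;\R^{n\times n}_{\rm sym})$ that contains the constant $I$. By the Hahn--Banach theorem it would extend to a positive functional, that is, to a positive semidefinite measure that balances $g$. This is excluded.

For small $t>0$, the map $y_0:=\id+tu$ satisfies $\|\nabla y_0\|<1$ on $\Ob$ and $\pair g{y_0-\id}=t\pair gu>0$.

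\medskip

For (ii), fix such a $t$ and test $c_{\delta g,\e}(\omega_\e)$ with the map given by Theorem \ref{thm:fold} for $K=\Ob$. The claim follows because $W\le C\dist(\cdot,SO(n))$ on bounded sets.

\medskip

For (i), we modify $W$ outside the ball of radius $r$ about $I$ so that it is finite and continuous. We check the hypothesis of Lemma \ref{lem:wrinkle} for $y_0$, with $f=0$, $\Lambda=C\sqrt t$ and any $\gamma>0$.

Let $F=\nabla y_0(x)$ and $\nu\in\Sph$. Choose an orthonormal basis $\tau_1,\dots,\tau_{n-1}$ of $\nu^\perp$ such that the vectors $F\tau_i$ are mutually orthogonal. Their lengths satisfy $1-Ct\le\lambda_i\le1$. Split $F$ into the two matrices
\[
F\pm\sqrt{1-\lambda_1^2}\;\mathbf n\otimes\tau_1,
\]
where $\mathbf n$ is a unit normal to $F(\nu^\perp)$. For both, the images of the $\tau_i$ remain orthogonal, and the image of $\tau_1$ has length one. Repeat this for $\tau_2,\dots,\tau_{n-1}$, each time with the current normal.

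The result is a finite laminate with barycenter $F$. Its atoms $F'$ are isometric on $\nu^\perp$ and satisfy $|F'-I|\le C\sqrt t$. For each of them there is $b$ with $|b|\le C\sqrt t$ and $F'+b\otimes\nu\in SO(n)$. By the usual construction of laminates \cite{Da}, there is $\psi\in C_c^\infty((0,1)^n;\R^n)$ with $|\nabla\psi|\le C\sqrt t$ such that $F+\nabla\psi$ is locally equal to one of the atoms outside a set of arbitrarily small measure. With the corresponding field $b$, cut off on a small set, we obtain \eqref{eq:cell}.

Now take $t=cr^2$ with $c$ small, apply Lemma \ref{lem:wrinkle}, and let $\gamma\to0$ slowly with $\e$. For small $\e$ we have $|\nabla y_\e-I|\le r<1$ on $\R^n$, so $y_\e$ is an orientation preserving bi-Lipschitz homeomorphism. The other assertions of (i) follow from the lemma. \qed

\subsection{One step in the unit ball of matrices}
In this subsection and the next, constants depend only on $n$ unless indicated. Let $\B:=\{F:\|F\|<1\}$. For $F\in\B$ we use the coordinates
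\[
F_X:=F+HXG,\qquad G=G_F:=(I-F^TF)^{1/2},\quad H=H_F:=(I-FF^T)^{1/2}.
\]
Since $FG=HF$, we have
\[
I-F_X^TF_X=G\,\big(I-F^TX-X^TF-X^TH^2X\big)\,G,
\]
and a similar identity holds for $I-F_XF_X^T$. Thus for $\|X\|\le\frac15$,
\begin{equation}\label{eq:comp}
F_X\in\B,\qquad\tfrac12G^2\le G_{F_X}^2\le2G^2,\qquad\tfrac12H^2\le H_{F_X}^2\le2H^2 .
\end{equation}
Let $\D(F):=1-\det F$, and let $\lambda_1\ge\dots\ge\lambda_n$ be the singular values of $F$. Since $\lambda_n\ge|\det F|$, we have $\|G\|\,\|H\|=1-\lambda_n^2\le2\D(F)$. Hence
\[
P_F(X):=\frac{\det F_X-\det F}{\D(F)}
\]
is a linear combination of the minors of $X$ of orders $1,\dots,n$, with coefficients that are bounded uniformly in $F$. Fix $r_0\le\frac15$ such that $|P_F(X)|\le\frac12$ for $\|X\|\le r_0$.

With an exponent $\alpha\in(0,1]$ to be chosen, we will decrease the function
\[
U(F):=\D(F)^{1/2}\det(I-F^TF)^{-\alpha}.
\]
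It controls the distance to the rotations:
\begin{equation}\label{eq:Udist}
\dist(F,SO(n))\le C\,\D(F)^{1/2}\le C\,U(F)\qquad\text{for }F\in\B .
\end{equation}
Indeed, if $\det F\ge0$, then $\dist^2(F,SO(n))=\sum_i(1-\lambda_i)^2\le n\D(F)$. Otherwise $\D(F)\ge1$. The quotients
\[
\Phi_F(X):=\frac{U(F_X)}{U(F)}=(1-P_F(X))^{1/2}\det\big(I-F^TX-X^TF-X^TH^2X\big)^{-\alpha}
\]
are bounded in $C^2(\{\|X\|\le r_0\})$, uniformly in $F$ and $\alpha$.

\begin{lemma}\label{lem:step}
One can choose $\alpha=\alpha(n)$ such that for every $\theta>0$ there are $c_1,C_1,\kappa_1>0$ with the following property. Let $F\in\B$, and let $O$ be open with $|O\cap B_1|\le\kappa_1$. Let $\mu$ be an absolutely continuous probability measure on $B_1$ with $\mu(O)=1$ and $\mu(B_{1/2})\ge\theta$. Then there is $\varphi\in C_c^\infty(B_{7/8};\R^n)$ with
\[
\|\nabla\varphi\|\le\frac{r_0}2,\qquad\min\{1,\dist(\cdot,O^c)\}\,|\nabla^2\varphi|\le C_1,\qquad\int\Phi_F(\nabla\varphi)\dd\mu\le1-c_1 .
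\]
\end{lemma}

\begin{proof}
Write $F=R\Lambda R'$ with $R,R'\in O(n)$ and $\Lambda=\operatorname{diag}(\lambda_i)$.

\emph{Case 1: $\det F>-\frac12$.} Here we gain from the concavity of the square root. For $X=r_0RR'$,
\[
|\det F_X-\det F|=\prod_i\big(\lambda_i+r_0(1-\lambda_i^2)\big)-\prod_i\lambda_i\ge r_0^n(1-\lambda_n^2).
\]
Moreover $1-\lambda_n\ge(1-|\det F|)/n\ge\D(F)/(3n)$. So the coefficients of $P_F$ are bounded away from zero in norm.

Fix $\psi\in C_c^\infty(B_1;\R^n)$ with $\|\nabla\psi\|\le r_0/2$ such that no nonzero combination of minors vanishes on $\nabla\psi(B_1)$. It suffices that $\nabla\psi$ take finitely many generic values on small balls. Then $\int P_F(\nabla\psi)^2\ge c$. Also $\int P_F(\nabla\psi)=0$, because minors are null Lagrangians. We have $(1-P)^{1/2}\le1-P/2-P^2/16$ for $|P|\le\frac12$, and the second factor of $\Phi_F$ is $1+O(\alpha)$. So we can fix $\alpha=\alpha(n)$ such that
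\[
\int_{B_1}(\Phi_F(\nabla\psi)-1)\dd\zeta\le-c .
\]
Let $\chi\in C_c^\infty(B_{3/4})$ be a probability density that is bounded below on $B_{1/2}$. Let $s<\frac18$ and $\varphi=s\psi((\cdot-z)/s)$, where $z$ is random with density $\chi$. The mean of $\int(\Phi_F(\nabla\varphi)-1)\dd\mu$ equals
\[
s^n\int\!\!\int_{B_1}\big(\Phi_F(\nabla\psi(\zeta))-1\big)\chi(x-s\zeta)\dd\zeta\dd\mu(x)\le s^n(-c\theta+Cs).
\]
Choose $s=s(\theta)$ small, and then a value of $z$ that does not exceed the mean.

\emph{Case 2: $\det F\le-\frac12$.} Here we gain from the smallness of $O$. All $\lambda_i$ are at least $\frac12$, and
\[
A:=\nabla\Phi_F(0)=-\frac{H(\cof F)G}{2\D(F)}+2\alpha F=R\Big(\frac{|\det F|}{2\D(F)}(I-\Lambda^2)\Lambda^{-1}+2\alpha\Lambda\Big)R'.
\]
So $\|A^{-1}\|\le1/\alpha$. Let $\varphi_0$ be given by Lemma \ref{lem:div} with $D=B_{7/8}$ and $K=\overline{B_{1/2}}$. Set $\varphi=-tA^{-T}\varphi_0$. Then $A:\nabla\varphi=-t\dv\varphi_0$, and hence $\int\Phi_F(\nabla\varphi)\dd\mu\le1-ct+Ct^2$. Choose $t=t(\theta)$ small.
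\end{proof}

\subsection{Proof of Theorem \ref{thm:fold}}
We iterate Lemma \ref{lem:step} on ellipsoids adapted to the current gradient. Each step reduces $\int_\omega U(\nabla y)$ by a fixed factor, and increases the density of $\omega$ in the relevant ellipsoids by a bounded factor. This leaves room for about $\log(1/\e)$ steps.

We may assume that $\e$ is small, since otherwise $y=y_0$ works. Put $R:=\e^{1/(2n)}$. Call a smooth map $y$ \emph{admissible} if $\nabla y\in\B$ on the closed $3R$-neighborhood of $K$. The map $y_0$ is admissible.

\emph{Step 1: Adapted ellipsoids.} Let $\gamma\le r_0/2$ be a small constant, to be fixed in Step 3. Let $y$ be admissible and $\dist(x,K)\le2R$. Write $G_x,H_x$ for the matrices associated with $\nabla y(x)$, and set $E_x(r):=x+rG_x^{-1}B_1$. Let $\rho(x)>0$ be the largest $r$ such that $r\|G_x^{-1}\|\le R$ and
\[
r\,\big|H_x^{-1}\nabla^2y(x')[G_x^{-1}v,G_x^{-1}v']\big|\le\gamma\qquad\text{for all }x'\in E_x(r),\ |v|,|v'|\le1 .
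\]
On $E_x(\rho(x))$ we then have
\begin{equation}\label{eq:Y}
\nabla y=\nabla y(x)+H_xYG_x\quad\text{with }\|Y\|\le\gamma .
\end{equation}
By \eqref{eq:comp}, $\rho(x')\ge\rho(x)/3$ for $x'\in E_x(\rho(x)/2)$. Exchanging the roles of the points, we also get $\rho(x')\le3\rho(x)$ for $x'\in E_x(\rho(x)/4)$. Consequently, if $x,x'\in\omega$ and $E_x(\rho(x)/4)$ meets $E_{x'}(\rho(x')/4)$, then
\begin{equation}\label{eq:slow}
\rho(x)\le9\rho(x')\qquad\text{and}\qquad|G_xv|\le2|G_{x'}v|\quad\text{for all }v .
\end{equation}
Define
\[
\mathcal I(y):=\int_\omega U(\nabla y)\dd x,\qquad Z(y):=\sup_{x\in\omega}\ \sup_{r\ge\rho(x)}\frac{|\omega\cap E_x(r)|}{|E_x(r)|}.
\]
We will find $c_2,Z_*>0$ and $C_2>1$, depending only on $n$, with the following property. If $y$ is admissible and $Z:=Z(y)<Z_*$, there is an admissible $\tilde y$ with
\begin{equation}\label{eq:iter}
\mathcal I(\tilde y)\le(1-c_2)\mathcal I(y),\qquad Z(\tilde y)\le C_2Z,\qquad|\tilde y-y|\le R .
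\end{equation}

\emph{Step 2: A covering.} We use the standard covering for slowly varying metrics, compare \cite[Section 1.4]{Ho}. Take a maximal family of points $x_i\in\omega$ such that the ellipsoids $E_{x_i}(\rho(x_i)/200)$ are disjoint. It is finite, because $\rho$ is bounded below on $K$. Put $r_i:=\rho(x_i)/5$, $E_i:=E_{x_i}(r_i)$ and $F_i:=\nabla y(x_i)$. By \eqref{eq:slow}, the ellipsoids $\frac12E_i:=E_{x_i}(r_i/2)$ cover $\omega$. By \eqref{eq:slow} and a comparison of volumes, each $E_i$ meets at most $J=J(n)$ of the $E_k$, including itself.

Let $m_i:=U(F_i)|\omega\cap E_i|$ and $\theta:=1/(8J)$. Call $i$ \emph{good} if $|\omega\cap\frac12E_i|\ge\theta|\omega\cap E_i|>0$. For small $\gamma$, \eqref{eq:Y} gives $\frac12\le U(\nabla y)/U(F_i)\le2$ on $E_i$. Therefore $\sum_im_i\le2J\,\mathcal I(y)$, and
\[
\mathcal I(y)\le2\sum_iU(F_i)\,|\omega\cap\tfrac12E_i|\le2\sum_{i\text{ good}}m_i+\tfrac12\mathcal I(y).
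\]
The good ellipsoids split into $J$ disjoint families. We select one of these families such that
\begin{equation}\label{eq:sel}
\sum_{i\text{ selected}}m_i\ge\frac{\mathcal I(y)}{4J}.
\end{equation}

\emph{Step 3: The perturbation.} For a selected $i$ we use the coordinate $z=G_{x_i}(x-x_i)/r_i$. In this coordinate $E_i$ becomes $B_1$, and $\omega$ becomes a set $\omega_i$ with $|\omega_i\cap B_s|\le Z|B_s|$ for all $s\ge5$.

Let $T\ge5^n$, and let $O_i$ be the union of all open balls in which $\omega_i$ has density greater than $TZ$. A ball of radius $s\ge1$ that meets $B_1$ lies in $B_{5s}$, so it is not among them. By Vitali's lemma,
\[
|O_i\cap B_1|\le\frac{3^n|\omega_i\cap B_5|}{TZ}\le\frac CT .
\]
Fix $T$ such that this is at most $\kappa_1$, and put $Z_*=1/T$. Since $TZ<1$, the set $O_i$ contains almost every point of $\omega_i$.

Let $\varphi_i$ be given by Lemma \ref{lem:step} for $F_i$, $O_i$ and the normalized Lebesgue measure on $\omega_i\cap B_1$. Define
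\[
\tilde y(x):=y(x)+\sum_{i\text{ selected}}r_iH_{x_i}\varphi_i\big(G_{x_i}(x-x_i)/r_i\big).
\]
Then $|\tilde y-y|\le R$. On $E_i$ we have $\nabla\tilde y=(F_i)_{Y+\nabla\varphi_i}$ with $\|Y\|\le\gamma$, so $\tilde y$ is admissible by \eqref{eq:comp}. Moreover
\[
\int_{\omega\cap E_i}\big(U(\nabla\tilde y)-U(\nabla y)\big)\dd x=U(F_i)\int_{\omega\cap E_i}\big(\Phi_{F_i}(Y+\nabla\varphi_i)-\Phi_{F_i}(Y)\big)\dd x\le(-c_1+C\gamma)m_i .
\]
Neither $J$ nor $c_1$ depends on $\gamma$. We fix $\gamma$ with $C\gamma\le c_1/2$. Then \eqref{eq:sel} gives the first inequality in \eqref{eq:iter}.

\emph{Step 4: The new density.} Let $x\in\omega$, and let $\tilde\rho$ and $\tilde E_x$ refer to $\tilde y$. The $k$-th perturbation is supported in $\frac78E_k$. By \eqref{eq:slow}, if $x\notin E_k$, then $E_x(10^{-3}\rho(x))$ does not meet this support.

If $x$ lies in no selected ellipsoid, it follows that $\tilde\rho(x)\ge10^{-3}\rho(x)$ and $\tilde E_x=E_x$. So $\omega$ has density at most $CZ$ in $\tilde E_x(r)$ for all $r\ge\tilde\rho(x)$.

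Now let $x$ lie in a selected $E_i$ and have coordinate $z$. Put $d:=\min\{1,\dist(z,O_i^c)\}$. By \eqref{eq:comp}, the matrices $G^2$ and $H^2$ of $\nabla\tilde y(x)$ are comparable to those of $F_i$. If $d>0$, then on the ball of radius $cd$ about $z$ only the $i$-th perturbation is present, and $|\nabla^2\varphi_i|\le2C_1/d$ there. Hence $\tilde\rho(x)\ge c\,d\,r_i$, which is trivial if $d=0$.

So for $r\ge\tilde\rho(x)$, the ellipsoid $\tilde E_x(r)$ is contained, in the coordinate $z$, in a ball about $z$ of comparable volume and of radius greater than $d$. If $d<1$, this ball meets $O_i^c$, so $\omega_i$ has density at most $TZ$ in it. If $d=1$, the density is at most $5^nZ$, as in Step 3. This completes the proof of \eqref{eq:iter}.

\emph{Step 5: Iteration.} In this step constants may depend on $K$ and $y_0$. For $y_0$ we have $\rho\ge cR$ on $K$. Since $|E_x(r)|\ge|B_r|$, this gives $Z(y_0)\le C\e R^{-n}=C\e^{1/2}$. Also $\mathcal I(y_0)\le C\e$. Let $N$ be the largest integer with $C_2^N\le\e^{-1/4}$. For small $\e$ we can apply \eqref{eq:iter} $N$ times. The resulting map $y$ satisfies
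\[
\mathcal I(y)\le C\e(1-c_2)^N\le C\e^{1+\beta},\qquad|y-y_0|\le NR\le C\e^\beta,
\]
for some $\beta>0$ that depends only on $c_2$, $C_2$ and $n$. The theorem follows from \eqref{eq:Udist}. \qed

\appendix

\section{Proof of Lemma \ref{lem:div}}

Choose a compact set $K'$ and an open set $D'$ with $K\subset\operatorname{int}K'$ and $K'\subset D'\Subset D$.

\emph{Step 1: Without the bound on second derivatives.} We claim that there are $c,\kappa_0>0$ with the following property. If $\lambda\in L^1(\R^n)$ satisfies
\[
\lambda\ge0,\qquad\int\lambda\le1,\qquad\int_{K'}\lambda\ge\theta,\qquad|\{\lambda\ne0\}\cap D'|\le\kappa_0,
\]
then there is $\varphi_0\in C_c^\infty(D';\R^n)$ with $|\nabla\varphi_0|\le1$ and $\int\lambda\dv\varphi_0\ge c$. The argument is that of \cite{DPR}.

If the claim fails, there are such $\lambda_k$ that tend to zero in measure in $D'$ and satisfy $|\int\lambda_k\dv\varphi|\le k^{-1}\|\nabla\varphi\|_\infty$ for all $\varphi\in C_c^\infty(D';\R^n)$. By the Hahn--Banach theorem, there are matrix valued measures $\tau_k$ on $D'$ of mass at most $1/k$ with $\int\lambda_k\dv\varphi=\int\nabla\varphi:\mathrm d\tau_k$. Testing with gradients gives $\Delta\lambda_k=\dv\dv\tau_k$ in $D'$.

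Mollify $\lambda_k$ and $\tau_k$ at a scale tending to zero, so small that the mollifications $\tilde\lambda_k,\tilde\tau_k$ satisfy $\|\tilde\lambda_k-\lambda_k\|_{L^1}\to0$. Let $u_k$ be the Newtonian potential with $\Delta u_k=\dv\dv\tilde\tau_k$. Then $u_k\to0$ in distributions. By the weak type $(1,1)$ estimate for singular integrals \cite[Chapter II]{St}, also $u_k\to0$ in measure.

Along a subsequence, $\lambda_k$ converges to a measure $\lambda$ with $\lambda(K')\ge\theta$. On each relatively compact open subset of $D'$, the functions $\tilde\lambda_k-u_k$ are eventually harmonic. They converge to $\lambda$ in distributions, hence locally uniformly. They also converge to zero in measure. So $\lambda=0$ in $D'$, a contradiction.

\emph{Step 2: Smoothing at the scale $\dist(\cdot,O^c)$.} We may assume that $\mu$ is carried by $D$. Put $d:=\dist(\cdot,O^c)$. If $\kappa_0$ is small, then $d\le C\kappa_0^{1/n}$ on $D$. Let $\tilde d$ be a regularized distance \cite[Chapter VI]{St}. It vanishes on $O^c$, is smooth in $O$, and satisfies
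\[
cd\le\tilde d\le d,\qquad|\nabla\tilde d|\le C,\qquad|\nabla^2\tilde d|\le C/d\qquad\text{in }O .
\]
For $0<\gamma<\frac12$ define
\[
Tf(x):=\int f(x+\gamma\tilde d(x)\zeta)\varrho(\zeta)\dd\zeta,
\]
and define the measure $\lambda$ by $\int f\dd\lambda=\int Tf\dd\mu$. It is absolutely continuous and carried by $O$. For small $\kappa_0$ it satisfies $\lambda(K')\ge\theta$.

Let $\varphi_0$ be given by Step 1, and set $\varphi_1:=T\varphi_0$. This map is Lipschitz with constant at most $C$. Since $d$ is $1$-Lipschitz and small on $D$, the support of $\varphi_1$ is compact in $D$ if $\kappa_0$ is small. In $O$ we have
\[
\nabla\varphi_1(x)=\int\nabla\varphi_0(x+\gamma\tilde d(x)\zeta)\,\big(I+\gamma\,\zeta\otimes\nabla\tilde d(x)\big)\varrho(\zeta)\dd\zeta .
\]
Hence
\[
\int\dv\varphi_1\dd\mu\ge\int\dv\varphi_0\dd\lambda-C\gamma\ge c/2
\]
for a fixed small $\gamma$. Substituting $x'=x+\gamma\tilde d(x)\zeta$ in the formula for $\nabla\varphi_1$ and differentiating the kernel gives $|\nabla^2\varphi_1|\le C/d$ in $O$.

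Finally, mollify $\varphi_1$ at a small constant scale $s$. The bound $d\,|\nabla^2\varphi|\le C$ persists. Where $d\ge2s$ it is inherited, and where $d<2s$ it follows from $|\nabla^2\varphi|\le C/s$. Since $\mu$ is absolutely continuous, $\int\dv\varphi\dd\mu\ge c/4$ for small $s$. Dividing by a constant gives $|\nabla\varphi|\le1$. \qed

\end{document}
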